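\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\uh}{u^{\mathrm h}}
\newcommand{\wh}{w^{\mathrm h}}
\newcommand{\tu}{\tilde u}
\newcommand{\tw}{\tilde w}
\newcommand{\tv}{\tilde v}
\newcommand{\tom}{\tilde\omega}
\newcommand{\en}{\mathfrak e}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Breakdown of the hydrostatic approximation]{Breakdown of the hydrostatic approximation at the singularity of the inviscid primitive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

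\begin{document}

\begin{abstract}
The inviscid primitive equations are the formal limit of the Euler equations in a channel of small aspect ratio $\eps$. Their solutions can blow up, whereas two-dimensional Euler flows cannot. We determine what the stagnation-point singularity of \cite{CIL,CIQ} means for the Euler flow. For a family of analytic data independent of $\eps$, the hydrostatic limit holds in the whole channel up to the blow-up time $T$ and fails immediately afterwards. A vertical jet of speed $(t-T)^{1/2}$, up to a logarithm, erupts along the symmetry axis, every limit flow has a shock there, and the vorticity gradient becomes exponentially large in $1/\eps$. We also prove that hydrostatic balance fails in finite time for an explicit open set of smooth data, with no symmetry.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The inviscid primitive equations and the hydrostatic limit}

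Oceans and atmospheres are much wider than they are deep, and their large-scale models replace the vertical momentum equation by hydrostatic balance. With viscosity, this is justified for all times: the resulting primitive equations are globally well-posed \cite{CT} and are the limit of the anisotropic Navier--Stokes equations \cite{LT}. Without viscosity they can blow up \cite{CINT,Wong}. This paper is about what happens to the underlying fluid when they do.

After rescaling, the Euler equations in a periodic channel of aspect ratio $\eps$ read
\begin{equation}\label{euler}
\begin{cases}
u_t+uu_x+wu_z+p_x=0,\\
\eps^2(w_t+uw_x+ww_z)+p_z=0,\\
u_x+w_z=0,\qquad w|_{z=0,1}=0,
\end{cases}
\end{equation}
where $x\in\T=\R/2\pi\mathbb Z$ and $z\in[0,1]$. We always assume $\int_0^1u\,dz=0$. The physical vertical velocity is $\eps w$, and the vorticity $\omega=u_z-\eps^2w_x$ is transported. A smooth datum $u_0$ generates a global smooth solution $(u^\eps,w^\eps,p^\eps)$ for every $\eps>0$. Setting $\eps=0$ gives the inviscid primitive equations, or hydrostatic Euler equations,
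\begin{equation}\label{pe}
u_t+uu_x+wu_z+p_x=0,\qquad p_z=0,\qquad u_x+w_z=0,\qquad w|_{z=0,1}=0 .
\end{equation}

System \eqref{pe} is ill-posed in Sobolev spaces \cite{Ren,HKN} and locally well-posed for analytic data \cite{KTVZ}. Grenier \cite{Gre}, Brenier \cite{Bre03}, and Masmoudi and Wong \cite{MW} justified the limit $\eps\to0$ on time intervals where the solution of \eqref{pe} is regular and $u_{zz}$ does not vanish. The limit is known to fail near unstable shear flows \cite{Gre,BCE}. There the hydrostatic solution is steady, and the failure is seeded by a perturbation that depends on $\eps$. To our knowledge, no earlier result describes \eqref{euler} at or beyond a singular time of \eqref{pe}.

\subsection{The singularity at a boundary stagnation point}

If $u$ solves \eqref{pe} and is odd in $x$, then $u_x(t,0,z)$ solves the closed Proudman--Johnson equation, whose blow-up was studied by Childress et al.\ \cite{CISY}. Collot, Ibrahim and Lin \cite{CIL} found a stable regime of that equation in which
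\begin{equation}\label{cil}
-u_x(t,0,z)=\frac{1}{T-t}\Big(e^{-z|\log(T-t)|}+o(1)\Big)\qquad\text{as }t\uparrow T .
\end{equation}
Collot, Ibrahim and Qian \cite{CIQ} refined this expansion, identified the horizontal scale $(T-t)^{3/2}$ of a generic Burgers shock, and constructed the two-dimensional solution in a strip of that width around the axis. They view this singularity as a mechanism of small-scale creation, comparable to that of Kiselev and \v Sver\'ak \cite{KS}. Two questions must be answered before it can be regarded as a phenomenon of the fluid rather than of the model.
\begin{enumerate}
\item Does the Euler flow follow the singular solution all the way to $T$? Odd solutions have $u_{zz}=0$ on the axis, and \cite{CIQ} does not exclude an earlier singularity elsewhere.
\item What does the Euler flow do after $T$? Does hydrostatic balance actually fail?
\end{enumerate}

\subsection{Validity up to the blow-up time and eruption of a vertical jet}

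Let $U_0$ be real-analytic, odd and $2\pi$-periodic, with
\begin{equation}\label{hypU}
U_0<0\text{ on }(0,\pi),\quad U_0'(0)=-1,\quad -1<U_0'\le1\text{ on }(0,\pi],\quad U_0'''(0)>0,\quad U_0'(\pi)>0 .
\end{equation}
An example is $U_0=-\sin x$. We consider a current of thickness $\mu$ along the bottom:
\begin{equation}\label{data}
u_0(x,z)=U_0(x)\,\frac{e^{-z/\mu}-m(\mu)}{1-m(\mu)},\qquad m(\mu)=\mu\,(1-e^{-1/\mu}).
\end{equation}
Our first theorem answers both questions for these data.

\begin{theorem}\label{main}
Assume \eqref{hypU} and fix $\mu>0$ small enough. There are $T>0$ and a solution $(\uh,\wh)$ of \eqref{pe} with datum \eqref{data} which is smooth on $[0,T)\times\T\times[0,1]$ and blows up according to \eqref{cil}. The solutions of \eqref{euler} with the same datum satisfy the following. In \textup{(ii)--(iv)}, $t>T$ is any time close enough to $T$, $\ell=|\log(t-T)|$, and $c,C>0$ do not depend on $t$.
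\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.3em]
\item \emph{Hydrostatic limit before $T$.} For every $T'<T$,
\[
|u^\eps-\uh|+|w^\eps-\wh|+|\omega^\eps-\uh_z|=O(\eps^{1/4})\quad\text{uniformly on }[0,T']\times\T\times[0,1],
\]
and $\omega^\eps_x(\cdot,0,0)\to\uh_{xz}(\cdot,0,0)$ uniformly on $[0,T']$.
\item \emph{Vertical jet after $T$.}
\begin{gather*}
\liminf_{\eps\to0}\ \frac1{t-T}\int_T^t\!\!\int_0^1|\eps w^\eps(s,0,z)|^2\,dz\,ds\ \ge\ c\,(t-T),\\
\limsup_{\eps\to0}\ \sup_{T\le s\le t,\ 0\le z\le1}|\eps w^\eps(s,0,z)|^2\ \le\ C\,(t-T)\,\ell^{3}.
\end{gather*}
\item \emph{Shock.} Every weak-$*$ limit point $u^*$ of $(u^\eps)$ in $L^\infty$ is Lipschitz in $z$ and is discontinuous across the axis:
\[
\liminf_{r\to0}\ \frac1r\int_T^t\!\!\int_0^r\big(u^*(s,-x,0)-u^*(s,x,0)\big)\,dx\,ds\ \ge\ c\,(t-T)^{3/2}\ell^{-3/2}.
\]
\item \emph{Small-scale creation.}
\[
\liminf_{\eps\to0}\ \eps\log\omega^\eps_x(t,0,0)\ \ge\ c\,(t-T)^{3/2}\ell^{-15/2}.
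\]
\end{enumerate}
\end{theorem}

\begin{remark}
The physical vertical velocity is thus $O(\eps)$ before $T$ and of order one just after it. By \eqref{q0} below, the time integral of $p^\eps(s,0,0)-\int_0^1p^\eps(s,0,z)\,dz$ over $[T,t]$ is at least $\frac c2(t-T)^2$ in the limit. Hence $T$ is exactly the time at which the balance $p_z=0$ is lost. The speed $(t-T)^{1/2}$ is the amplitude of a newborn Burgers shock, in agreement with the scale found in \cite{CIQ}. The quantity $\omega^\eps_x(t,0,0)$ is nondecreasing in $t$, so it exceeds $e^{c'/\eps}$ at all later times. We do not identify $u^*$ after $T$, and we do not claim that the logarithms are sharp.
\end{remark}

\subsection{Breakdown for an open set of data without symmetry}

The family \eqref{data} is not open. Our second theorem shows that the breakdown itself needs neither symmetry nor analyticity, although it gives only an upper bound for the time. We write $\langle\cdot\rangle$ for the mean over $\T$.

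\begin{theorem}\label{open}
Let $u_0$ be smooth with $\int_0^1u_0\,dz=0$. Let $\varphi_0$ be the mean-free primitive of $u_0(\cdot,0)-\langle u_0(\cdot,0)\rangle$, and assume
\begin{equation}\label{crit}
\big(\max\varphi_0\big)^2>\frac{2\pi^2}{3}\Big\langle\int_0^1u_0^2\,dz\Big\rangle .
\end{equation}
Then there are $T_1,c>0$ such that, for all small $\eps$,
\[
\int_0^{T_1}\Big\|p^\eps|_{z=0}-\int_0^1p^\eps\,dz\Big\|_{L^\infty}dt\ge c,\qquad \int_0^{T_1}\|\eps w^\eps\|_{L^\infty}\,dt\ge c .
\]
If in addition
\begin{equation}\label{sign}
u_0\text{ is odd in }x\quad\text{and}\quad\partial_zu_0\ge c_0\sin x\ \text{ on }[0,\pi]\times[0,1]\ \text{ for some }c_0>0,
\end{equation}
then also $\int_0^{T_1}\!\int_0^1|\eps w^\eps(t,0,z)|^2dz\,dt\ge c$, and $\omega^\eps_x(t,0,0)\ge e^{c/\eps}$ for all $t\ge T_1$.
\end{theorem}

\begin{remark}
Condition \eqref{crit} is open in the uniform norm. It holds for any nonconstant wall velocity carried by a thin enough layer, in particular for \eqref{data} with $\mu$ small.
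\end{remark}

\subsection{Ideas of the proof}

Before $T$ we need the hydrostatic solution in the whole channel. We use the vorticity as vertical coordinate, in the spirit of Zakharov \cite{Zak} and Brenier \cite{Bre99}. This turns \eqref{pe} into a family of Burgers equations coupled by a pressure whose size is the thickness $\nu$ of the current. We solve it by a weighted Cauchy--Kovalevskaya argument \cite{Nis,Asa} and by repeated rescaling, as in \cite{BKL}, around the stable Burgers profile \cite{CGM}. The solution satisfies $u-B(t,x)=Gu_{zz}$ with $G>0$. This is Arnold's stability condition \cite{Arn}, and it does not degenerate on the axis. It yields a relative energy of the type used in \cite{Gre,Bre03}, and thus the convergence.

After $T$ there is no hydrostatic solution to compare with. We use instead an exact momentum balance along the wall, related to the monotonicity of the center of vorticity in \cite{ISG}. If the kinetic energy near the axis is small, the inflow along the wall obeys a Riccati inequality. The only term that can prevent its blow-up is $\int_0^1|\eps w(t,0,z)|^2dz$. Since the Euler flow does not blow up, this term must become of order one.

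The main difficulty is to show that the local energy stays small across $T$, for a flow that may be very irregular at scale $\eps$. In self-similar units the vorticity is of size $1/\nu$, so the layer could roll up into fast vortices and bring energy from a distance $R\approx\nu^{-3/2}$. We compare the flow with a frozen exponential profile. For this profile $G$ is constant, so the relative energy estimate holds for perturbations of any size. The initial error is about $\nu^3R^{5/3}\approx\nu^{1/2}$, which is small. The logarithmic thinning of the layer found in \cite{CIL} is therefore what forces the jet to start exactly at $T$.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{s:not} fixes the notation. Section \ref{s:pe} constructs the hydrostatic solution, and Section \ref{s:before} proves convergence before $T$. Section \ref{s:wall} derives the balance on the wall and proves Theorem \ref{open}. Section \ref{s:after} completes the proof of Theorem \ref{main}.

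\section{Notation and elementary properties}\label{s:not}

Constants $c,C>0$ may change from line to line. We write $A\approx B$ if $cB\le A\le CB$, and $A\sim B$ if $A/B\to1$. Except in Section \ref{s:pe}, $(u,w,p)$ solves \eqref{euler}, and we set
\[
W=\eps w,\quad v=(u,W),\quad U=u|_{z=0},\quad \psi=\int_0^zu\,dz',\quad D=\partial_t+u\partial_x+w\partial_z .
\]
In the isotropic variable $y=x/\eps$, the gradient and Laplacian are $\nabla_\eps=(\eps\partial_x,\partial_z)$ and $\Delta_\eps=\eps^2\partial_x^2+\partial_z^2$. Then $\psi$ vanishes on both walls, $|v|=|\nabla_\eps\psi|$, and
\begin{equation}\label{iso}
\Delta_\eps\psi=\omega,\qquad D\omega=0,\qquad \eps v_t+\nabla_\eps\cdot(v\otimes v)+\nabla_\eps p=0 .
\end{equation}
Since $\int_0^1(p+u^2)\,dz$ does not depend on $x$, we normalize $p$ so that it vanishes.

We use the standard bound for the Green function of the slab $\R^{N-1}\times(0,1)$. If $\Phi$ and $\Delta\Phi$ are bounded and $\Phi$ vanishes on the boundary, then
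\begin{equation}\label{green}
|\nabla\Phi(P)|\le C\int|P-P'|^{1-N}e^{-|P-P'|}\,|\Delta\Phi(P')|\,dP' .
\end{equation}
With $N=2$, in the variables $(y,z)$, this gives
\begin{equation}\label{bdd}
\|v\|_{L^\infty}+\|\omega\|_{L^\infty}\le C\qquad\text{uniformly in }t\ge0\text{ and }\eps\le1 .
\end{equation}

Assume \eqref{sign}, which holds for \eqref{data}. For small $\eps$ the initial vorticity is at least $\frac12c_0\sin x$ on the invariant half cell $0\le x\le\pi$. By transport and the maximum principle,
\begin{equation}\label{pos}
\omega\ge0,\quad\psi\le0,\quad U\le0\quad\text{on the half cell},\qquad w_z(t,0,0)=-U_x(t,0)\ge0 .
\end{equation}
Differentiating $D\omega=0$ at the origin gives
\begin{equation}\label{corner}
\omega_x(t,0,0)=\omega_x(0,0,0)\exp\int_0^tw_z(s,0,0)\,ds,\qquad \omega_x(0,0,0)\ge c_0/2 .
\end{equation}

\section{The hydrostatic solution up to the blow-up time}\label{s:pe}

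In this section $u$ denotes a solution of \eqref{pe}. The Burgers profile $\Psi$ is defined by $\Psi+\Psi^3=-x$, so that $\Psi=-x+x^3+O(x^5)$. The main result of the section is the following.

\begin{proposition}\label{p:pe}
For small $\mu$, system \eqref{pe} has an odd solution with datum \eqref{data} which is smooth on $[0,T)\times\T\times[0,1]$, satisfies \eqref{cil}, and has the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.3em]
\item There are smooth functions $B(t,x)$ and $G(t,x,z)>0$ such that $u-B=Gu_{zz}$.
\item There are times $t_n\uparrow T$ and scales $\tau_n,\lambda_n,\nu_n$ with
\begin{equation}\label{scales}
\tau_n\sim T-t_n,\qquad\tau_{n+1}\sim\tau_n/4,\qquad\lambda_n\approx\tau_n^{3/2},\qquad\nu_n\sim|\log\tau_n|^{-1},
\end{equation}
for which the following holds. Set $u_n(x,z)=\frac{\tau_n}{\lambda_n}u(t_n,\lambda_nx,z)$ and $U_n=u_n|_{z=0}$ for large $n$. Then $U_n\to\Psi$ uniformly near $x=0$, and
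\begin{align}
|U_n|+(1+|x|)|U_n'|+\nu_n|\partial_zu_n|&\le C(1+|x|)^{1/3}&&\text{for }|x|\le\pi/\lambda_n,\label{size}\\
|\nu_n\partial_zu_n+U_ne^{-z/\nu_n}|&\le C\nu_n|\log\nu_n|\,(1+|x|)^{1/3}e^{-z/(2\nu_n)}&&\text{for }|x|\le\nu_n^{-2}.\label{shape}
\end{align}
\end{enumerate}
\end{proposition}

\subsection{The vorticity as vertical coordinate}

Let $\Sigma\subset\C$ be bounded, open and convex, and let $K\subset\Sigma$ be compact and convex with $0\in K$. Let $0<\nu\le1$, let $V$ be holomorphic on $\Sigma$ with $|V(\sigma)-\sigma|<\eta$, and let $\operatorname{dist}(U,K)<\eta$. For small $\eta$, $V$ has an inverse $F$ on a fixed convex neighborhood of $K$, with $F'=1+O(\eta)$. We associate with $(V,U)$ the vertical profile defined by
\begin{equation}\label{column}
\nu u_z=-F(u),\qquad u|_{z=0}=U .
\end{equation}
Thus $u=V(\sigma)$ with $\sigma=-\nu u_z$. Put $B=V(0)=O(\eta)$. Since $F(u)=(u-B)(1+O(\eta))$,
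\begin{equation}\label{expo}
u-B=(U-B)\,e^{-(1+O(\eta))z/\nu},\qquad-\nu u_z=(U+O(\eta))\,e^{-(1+O(\eta))z/\nu}.
\end{equation}
In particular $u$ stays within $O(\eta)$ of the segment $[0,U]$, so it is defined for all $z\in[0,1]$. The functional
\begin{equation}\label{P}
P_\nu[V,U]:=\Big(\int_0^1u\,dz\Big)^2-\int_0^1u^2\,dz=-\frac\nu2U^2+O\big(\nu(\nu+\eta)\big)
\end{equation}
is holomorphic in $(V,U)\in H^\infty(\Sigma)\times\C$. The expansion follows from \eqref{expo}, because $u$ may be replaced by $u-B$ in the definition.

We now let $V=V(t,x,\sigma)$ and $U=U(t,x)$ solve
\begin{equation}\label{VU}
V_t+VV_x+p_x=0,\qquad U_t+UU_x+p_x=0,\qquad p=P_\nu[V(t,x,\cdot),U(t,x)] .
\end{equation}
Define $u$ by \eqref{column} and $w=-\int_0^zu_x$. The inverse $F(t,x,u)$ of $V$ satisfies $F_t+uF_x=p_xF_u$. Hence the residual $\mathcal R=u_t+uu_x+wu_z+p_x$ satisfies $\nu\mathcal R_z=-F_u\mathcal R$. It vanishes at $z=0$, so it vanishes identically. Integrating it in $z$, we find that $Q=\int_0^1u\,dz$ solves
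\begin{equation}\label{Q}
Q_t+(2Q-u|_{z=1})\,Q_x=0 .
\end{equation}
A real periodic solution of \eqref{VU} with $Q=0$ initially therefore yields a solution of \eqref{pe}. Moreover $u_{zz}=\sigma/(\nu^2V_\sigma)$, so property (a) holds with
\[
G=\nu^2\,V_\sigma(t,x,\sigma)\int_0^1V_\sigma(t,x,\theta\sigma)\,d\theta>0,\qquad\sigma=-\nu u_z .
\]

We record three facts about \eqref{VU}. First, for $\tau,\lambda,\nu'>0$, the functions
\begin{equation}\label{scaling}
\frac\tau\lambda V\Big(t'+\tau t,\lambda x,\frac{\lambda\nu}{\tau\nu'}\sigma\Big),\qquad\frac\tau\lambda U(t'+\tau t,\lambda x)
\end{equation}
solve \eqref{VU} with parameter $\nu'$, and describe the velocity $\frac\tau\lambda u(t'+\tau t,\lambda x,z)$.

Second, \eqref{VU} is local in $x$. Two real solutions on a rectangle $[t',t'']\times I$, holomorphic in $(x,\sigma)$, which agree at time $t'$ agree throughout. This follows from uniqueness in the abstract Cauchy--Kovalevskaya theorem \cite{Nis} and analytic continuation. It allows us to glue local solutions.

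Third, let $U$ be odd in $x$ and $V$ be odd in $(x,\sigma)$, and write
\[
U=-ax+bx^3+\cdots,\qquad V=\alpha x+\gamma\sigma+\cdots,\qquad\hat\nu(t)=\nu\gamma(t).
\]
Then $\gamma'=-\alpha\gamma$ by \eqref{VU}, and $u_x(t,0,z)=\alpha-(a+\alpha)e^{-z/\hat\nu}$ by \eqref{column}. The condition $Q_x(t,0)=0$ is propagated by \eqref{Q}, and under this condition
\begin{equation}\label{axis}
\alpha=\frac{a\,m(\hat\nu)}{1-m(\hat\nu)},\qquad-u_x(t,0,z)=a\,\frac{e^{-z/\hat\nu}-m(\hat\nu)}{1-m(\hat\nu)},\qquad\Big(\frac1{\hat\nu}\Big)'=\frac\alpha{\hat\nu}=a\,(1+O(\hat\nu)).
\end{equation}

\subsection{Perturbation of the Burgers equation}

Let $d:[0,t_*]\times\C\to\R$ be continuous, bounded above and $1$-Lipschitz in $x$. Assume that for some $\kappa>0$,
\begin{equation}\label{dom}
d(t-s,x-s\sigma)\ge d(t,x)+\kappa s\qquad\text{for }\sigma\in\Sigma,\ 0\le s\le t .
\end{equation}
Let $U^*_0$ be holomorphic on $\{d(0,\cdot)>0\}$, with values in $K$. If $d(t,x)>0$, the map $\sigma\mapsto U_0^*(x-t\sigma)$ sends $\Sigma$ into $K$. It thus has a unique fixed point $U^*(t,x)$, which is attracting. The function $U^*$ is holomorphic in $x$ and solves the Burgers equation with datum $U_0^*$. We put $\xi=x-tU^*$.

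\begin{lemma}\label{l:ck}
Fix $d_0>0$. Let $\phi(x,\sigma)$ and $g(x)$ be holomorphic and bounded by $\eta$ for $d(0,x)>0$, $\sigma\in\Sigma$. If $\eta+\nu$ is small enough, then \eqref{VU} has a solution with data $(\sigma+\phi,\,U_0^*+g)$ on $\{d>d_0\}\times\Sigma$, holomorphic in $(x,\sigma)$, and
\[
V=\sigma+\phi(x-t\sigma,\sigma)+O(\nu+\eta^2),\qquad U=U^*+g(\xi)\,\xi_x+O(\nu+\eta^2).
\]
The constants depend only on $\Sigma,K,d,d_0,t_*$.
\end{lemma}

\begin{proof}
Replace $d$ by $d-d_0$. By Cauchy's estimates, on the new domain $\{d>0\}$ the $x$-derivatives of $U^*$ are bounded and those of the data $(\phi,g)$ are $O(\eta)$. The unknown $f=(V-\sigma,U-U^*)$ takes values in $H^\infty(\Sigma)\times\C$ and must solve
\[
\partial_tf_1+\sigma\partial_xf_1=\partial_xN_1,\qquad\partial_tf_2+\partial_x(U^*f_2)=\partial_xN_2,\qquad N_i=-\tfrac12f_i^2-P_\nu[\sigma+f_1,U^*+f_2].
\]
The evolution operator of the left-hand sides is
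\[
\mathcal T(s,t)h=\big(h_1(x-(t-s)\sigma,\sigma),\ h_2(X)X_x\big),\qquad X=x-(t-s)U^*(t,x).
\]
On functions continuous in $t$ and holomorphic in $(x,\sigma)$, we use the norm $\|h\|=\sup(|h|+d^{1/2}|h_x|)$. Cauchy's estimate gives $|h_{xx}|\le Cd^{-3/2}\|h\|$. We also have
\[
\int_0^t(d+\kappa s)^{-1/2}ds\le C,\qquad\int_0^t(d+\kappa s)^{-3/2}ds\le Cd^{-1/2}.
\]
By \eqref{dom}, the operator $h\mapsto\int_0^t\mathcal T(s,t)h_x(s)\,ds$ is therefore bounded for this norm.

By \eqref{P} and Cauchy's estimates, $P_\nu$ and its first two differentials are $O(\nu)$. On a ball of radius $C(\eta+\nu)$ we thus have $\|N(f)\|\le C'(\nu+\eta^2)$, and $N$ has Lipschitz constant $O(\eta+\nu)$. The map $f\mapsto\mathcal T(0,t)(\phi,g)+\int_0^t\mathcal T(s,t)\partial_xN(f)\,ds$ is a contraction of that ball, and its fixed point has the stated form.
\end{proof}

The equation shows that this solution is smooth in $t$. It is real, odd or periodic whenever the data and the domains have the corresponding symmetry.

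We shall use the following special case. Let $U_0^*$ be real-analytic near $I=[x_1,x_2]$, and let
\[
v_-<\min(0,\min_IU_0^*),\qquad v_+>\max(0,\max_IU^*_0),\qquad\max_I|\partial_xU_0^*|<L<1/t_* .
\]
For small $h>0$, take $d=\min\{\re x-x_1-v_+t,\ x_2+v_-t-\re x,\ h(1-Lt)-|\im x|\}$, and take for $\Sigma$ a rectangle slightly smaller than $(v_-,v_+)+i(-Lh,Lh)$. Then Lemma \ref{l:ck} applies on a complex neighborhood of any given compact subset of the trapezoid
\begin{equation}\label{trap}
0\le t\le t_*,\qquad x_1+v_+t<x<x_2+v_-t .
\end{equation}

\subsection{Renormalization near the axis}\label{ss:ren}

Fix a small $\rho>0$, depending only on $U_0$, and let $\mathbb P=\{|x|<\rho,\ |\sigma|<1.05\rho\}$. To \emph{normalize} an odd solution at a time $t'$ where $a,b>0$ is to apply \eqref{scaling} with $\tau=1/a$, $\lambda=\sqrt{a/b}$ and $\nu'=\hat\nu$. Normalizing at $t_n$ defines $\tau_n,\lambda_n,\nu_n$, and we call the new variables \emph{$n$-units}. In these units the data are
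\[
U=\Psi+g_n,\qquad V=\sigma+\alpha_nx+\phi_n,\qquad g_n=O(x^5),\quad\phi_n=O(|x|^3+|\sigma|^3),
\]
and $\alpha_n=O(\nu_n)$ by \eqref{axis}. Set $\delta_n=\sup_{|x|<\rho}|g_n|+\sup_{\mathbb P}|\phi_n|$.

\begin{lemma}\label{l:ren}
Let real odd data with $Q_x=0$ at $x=0$ be given at a time $t_0$, with $\delta_0+\nu_0$ small enough. Define inductively $t_{n+1}=t_n+\frac34\tau_n$. For every $n\geq 0$ the solution exists on $[t_n,t_{n+1}]\times\{|x|<\rho\lambda_n/6\}$. With $T=\lim t_n$, the quantities
\begin{equation}\label{small}
\delta_n,\qquad\nu_n,\qquad\frac{\lambda_{n+1}}{\lambda_n}-\frac18,\qquad\frac{T-t_n}{\tau_n}-1
\end{equation}
are $O(\delta_0+\nu_0)$, uniformly in $n$, and $1\le\nu_{n+1}^{-1}-\nu_n^{-1}\le2$. Moreover $\delta_n=O(\nu_n)$ as $n\to\infty$, and \eqref{scales} and \eqref{cil} hold.
\end{lemma}

\begin{proof}
In $n$-units, apply Lemma \ref{l:ck} with $U_0^*=\Psi$, $\Sigma=\{|\sigma|<1.05\rho\}$ and $d=\rho(1-1.1t)-|x|$. It gives a solution for $0\le t\le\frac34$ and $|x|<\rho/6$. Here $U^*=(1-t)^{1/2}\Psi(x/(1-t)^{3/2})$, so $U^*(\frac34,x)=\frac12\Psi(8x)$.

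Put $\eta_n=\nu_n+\delta_n^2$. The terms $\phi_n(x-t\sigma,\sigma)$ and $g_n(\xi)\xi_x$ do not contribute to $a$, $b$ or $\gamma$. Hence
\begin{equation}\label{ratios}
\frac{\tau_{n+1}}{\tau_n}=\frac14+O(\eta_n),\qquad\frac{\lambda_{n+1}}{\lambda_n}=\frac18+O(\eta_n),\qquad\frac{\nu_{n+1}}{\nu_n}=1+O(\eta_n),
\end{equation}
and on $\mathbb P$,
\[
\phi_{n+1}=2\phi_n\Big(\frac{x-3\sigma}8,\frac\sigma2\Big)+O(\eta_n),\qquad g_{n+1}=2\big(1-3\Psi'(x)\big)\,g_n\Big(\frac{x-3\Psi(x)}8\Big)+O(\eta_n).
\]
The argument of $\phi_n$ lies in $0.52\,\mathbb P$, and that of $g_n$ is $\frac x2(1+O(\rho^2))$. By the Schwarz lemma, the suprema of $\phi_n$ and $g_n$ are multiplied by at most $2(0.52)^3$ and $8\cdot2^{-5}+O(\rho^2)$ respectively. Both factors are less than $\frac13$, so
\[
\delta_{n+1}\le\tfrac13\delta_n+C(\nu_n+\delta_n^2)\le\tfrac12\delta_n+C\nu_n .
\]
Since $a=(1-t)^{-1}+O(\eta_n)$, the last identity in \eqref{axis} gives $\nu_{n+1}^{-1}-\nu_n^{-1}=\log4+O(\eta_n)\in[1,2]$. Thus $\nu_n$ decreases, $\delta_n\le\delta_0+2C\nu_0$, and the induction continues. With \eqref{ratios}, this proves the bounds on \eqref{small}.

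As $n\to\infty$ we obtain $\nu_n\approx1/n$ and $\delta_n=O(\nu_n)$. Consequently $\tau_{n+1}\sim\tau_n/4$ and $T-t_n\sim\tau_n$, and $a\sim(T-t)^{-1}$ in the original variables. Then \eqref{axis} gives $\hat\nu\sim|\log(T-t)|^{-1}$ and \eqref{cil}.

It remains to estimate $\lambda_n$. In $n$-units, \eqref{P} gives $p=-\frac12\nu_nU^2+O(\nu_n^2)$, whence
\[
a'=(1-\nu_n)a^2+O(\nu_n^2),\qquad b'=4(1-\nu_n)ab+O(\nu_n^2).
\]
So $b/a^4$ is multiplied by $1+O(\nu_n^2)$ during the $n$-th step. In the original variables its value at $t_n$ is $\tau_n^3/\lambda_n^2$, which therefore has a positive limit. This is the cancellation of logarithms discovered in \cite{CIQ}.
\end{proof}

\subsection{Extension to the whole channel}

\begin{proof}[Proof of Proposition \ref{p:pe}]
The datum \eqref{data} corresponds to $\nu=\mu$, $U=U_0$ and $V=\sigma-\frac{m(\mu)}{1-m(\mu)}U_0=\sigma+O(\mu)$. Let $b_0=U_0'''(0)/6$. We choose first a small $\tau>0$ and then a small $\mu$, and we set $t_0=1-\tau$ and $\lambda=(\tau^3/b_0)^{1/2}$.

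\smallskip
\noindent\textbf{Step 1: Entering the self-similar regime.}
Let $h=2\rho\lambda/\tau$. Since $|U_0'|\le1$ on $\R$, we have $|\im U_0|\le h(1+C_0h^2)$ for $|\im x|<h$. Apply Lemma \ref{l:ck} on $[0,t_0]$ with $U_0^*=U_0$ and
\[
\Sigma=\{|\re\sigma|<4,\ |\im\sigma|<h(1+2C_0h^2)\},\qquad d=h-h(1+3C_0h^2)t-|\im x| .
\]
We may assume $48C_0\rho^2\le b_0$, and then $d(t_0,0)\ge\frac34h\tau=\frac32\rho\lambda$. Near the origin the Burgers characteristics are $x=\tau\xi+t_0b_0\xi^3+O(\xi^5)$. Therefore $\frac\tau\lambda U^*(t_0,\lambda x)=\Psi(x)+O(\tau)$ for $|x|\le\frac54\rho$, and the normalizing scales of $U^*(t_0)$ are $\tau$ and $\lambda$. It follows that, as $\mu\to0$,
\[
\tau_0\to\tau,\qquad\lambda_0\to\lambda,\qquad\nu_0\to0,\qquad\limsup\delta_0\le C\tau .
\]
So Lemma \ref{l:ren} applies, with $\delta_0+\nu_0$ as small as we wish.

\smallskip
\noindent\textbf{Step 2: Intermediate scales.}
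Let $\beta=\rho^3/400$. In $n$-units, use \eqref{trap} with $U_0^*=\Psi$ and $I=[\beta/2,\ \rho/2+\rho^3/8]$. On $I$ we have $-\rho/2\le\Psi<0$ and $\max|\Psi'|<1$. We may thus take $v_+$ close to $0$, $v_-$ close to $-\rho/2$, and $t_*$ slightly larger than $1$. Since $\rho^3/8=50\beta$, the trapezoid then contains $[0,t_*]\times[\beta,20\beta]$. By \eqref{small}, the solution exists on each of the \emph{shells}
\[
[t_n,T]\times\{\beta\lambda_n\le|x|\le20\beta\lambda_n\},\qquad n\ge0,
\]
where it is within $O(\delta_n+\nu_n)$ of $(\sigma,U^*)$ in $n$-units. Consecutive shells overlap.

\smallskip
\noindent\textbf{Step 3: The outer region.}
Let $U^*$ be the Burgers solution of Step 1. If $\beta\lambda/2\le x\le\pi$, the characteristic through $(t_0,x)$ starts at some $\xi\in[c\sqrt\tau,\pi]$. By \eqref{hypU}, $U_0'(\xi)\ge-1+c\xi^2$. Hence
\[
|U^*_x(t_0,x)|=\frac{|U_0'(\xi)|}{1+t_0U_0'(\xi)}\le\frac1{(1+2c_1)\tau},
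\]
with $c_1\in(0,1)$ independent of $\tau$. Starting from time $t_0$, use \eqref{trap} with $t_*=(1+c_1)\tau$ on the intervals $[\beta\lambda/2,3]$ and $[1,2\pi-1]$. On the first of them $U^*<0$, so $v_+$ can be arbitrarily small. By \eqref{small}, $T-t_0<t_*$. For small $\mu$ we obtain the solution on $[t_0,T]\times[\beta\lambda_0,2\pi-\beta\lambda_0]$.

\smallskip
\noindent\textbf{Step 4: Conclusion.}
The rectangles of Lemma \ref{l:ren} and of Steps 1--3 cover $[0,T)\times\T$. Each piece starts from the restriction of the solution already built, so the pieces agree on their overlaps. By \eqref{Q} they define a smooth odd solution of \eqref{pe}, and (a) holds.

To prove \eqref{size} and \eqref{shape}, consider at time $t_n$ a point of the shell $j\le n$. The region $|x|\le\beta\lambda_n$ is treated as $j=n$, and the outer region as $j=0$. In $j$-units, $U$, $U_x$ and $\nu_ju_z$ are bounded, and \eqref{expo} holds with $\nu=\nu_j$ and $\eta=O(\nu_j)$. If $x$ is the position in $n$-units, then \eqref{scales} gives
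\[
\frac{\lambda_j}{\lambda_n}\approx1+|x|,\qquad\frac{\lambda_j/\tau_j}{\lambda_n/\tau_n}\approx(1+|x|)^{1/3}.
\]
Since $\nu_j\ge\nu_n$, this proves \eqref{size}. If $|x|\le\nu_n^{-2}$, then $n-j\le C|\log\nu_n|$, so $\nu_n/\nu_j=1+O(\nu_n|\log\nu_n|)$. Now \eqref{shape} follows from \eqref{expo}.
\end{proof}

\section{The hydrostatic limit before the blow-up time}\label{s:before}

\subsection{The relative energy}

Let $\bar u$ be smooth and independent of $\eps$, with $\int_0^1\bar u\,dz=0$ and $\bar u-B(t,x)=G\bar u_{zz}$, $G>0$. Let $\bar w=-\int_0^z\bar u_x$ and $\bar v=(\bar u,\eps\bar w)$. Given $\bar p(t,x)$, define the residual $f=\bar u_t+\bar u\bar u_x+\bar w\bar u_z+\bar p_x$. Tildes denote differences, such as $\tu=u-\bar u$, and $\tom=\tu_z-\eps^2\tw_x=\Delta_\eps\tilde\psi$. Set
\[
\en=\tfrac12\big(\tu^2+\eps^2\tw^2+G\tom^2\big),\qquad k=\tfrac12\big(\tu^2-\eps^2\tw^2\big).
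\]

\begin{lemma}\label{l:rel}
Every smooth solution of \eqref{euler} satisfies
\begin{equation}\label{rel}
\partial_t\int_0^1\en\,dz+\partial_x\int_0^1\big(u\en+p\tu+(\bar u-B)k\big)\,dz=\int_0^1(I_1+I_2)\,dz,
\end{equation}
where
\begin{align*}
I_1&=-\bar u_x\tu^2+(\bar u-B)_xk-G\bar u_{xz}\tu\tom+\tfrac12(DG)\tom^2-f\tu-Gf_z\tom,\\
I_2&=\eps^2\big(G\tom\,D\bar w_x-\tw\,D\bar w\big).
\end{align*}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{diff}
\begin{gathered}
D\tu+\tilde p_x=-\tu\bar u_x-\tw\bar u_z-f,\qquad\eps^2D\tw+\tilde p_z=-\eps^2D\bar w,\\
D\tom=-\tu\bar u_{xz}-\tw\bar u_{zz}-f_z+\eps^2D\bar w_x .
\end{gathered}
\end{equation}
Multiply these equations by $\tu$, $\tw$ and $G\tom$, and add them. Since $\tw\tom=(\tu\tw)_z+k_x$, the two source terms that contain $\tw$ without a factor $\eps$ combine into
\[
-\bar u_z\tu\tw-(\bar u-B)\tw\tom=-\partial_z\big[(\bar u-B)\tu\tw\big]-\partial_x\big[(\bar u-B)k\big]+(\bar u-B)_xk .
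\]
Integrate in $z$ and use $\int_0^1\bar p\,\tu\,dz=0$.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{main}\textup{(i)}]
Take $\bar u=\uh$ from Proposition \ref{p:pe}, with its pressure, so that $f=0$. Constants may depend on $T'$. The energy $\mathcal E=\iint\en\,dx\,dz$ vanishes at $t=0$.

We argue on a time interval where $\|\tw\|_{L^\infty}\le1$. There $|I_1|\le C\en$. In $I_2$, write $D\bar w=H+\tu\bar w_x+\tw\bar w_z$, with $H$ smooth and independent of $\eps$. Since $\tw=-\tilde\psi_x$,
\[
\Big|\iint\tw H\Big|=\Big|\iint\tilde\psi H_x\Big|\le C\|\tu\|_{L^2}.
\]
Hence $\mathcal E'\le C\mathcal E+C\eps^4$ and $\mathcal E\le C\eps^4$. In the variable $y$ this reads
\begin{equation}\label{L2}
\iint\tom^2\,dy\,dz\le C\eps^3\qquad\text{over one period.}
\end{equation}
As $\tom$ is bounded, its $L^{12/5}$ norm on unit squares is $O(\eps^{5/4})$. By \eqref{green} and H\"older's inequality, $|\tu|+\eps|\tw|\le C\eps^{5/4}$. For small $\eps$ this improves the assumption on $\tw$, so the bound holds on $[0,T']$. Then \eqref{diff} gives $|D\tom|\le C\eps^{1/4}$, and thus $|\tom|\le C\eps^{1/4}$.

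For the last assertion, let $\Lambda(t)=1+\sup|\omega/x|$, so that $|\tom/y|\le C\eps\Lambda$. Regard $\tilde\psi/y$ as a function on $\R^3\times(0,1)$, with $y$ the radial variable of $\R^3$. Its Laplacian is $\tom/y$, and by \eqref{L2},
\[
\iint|\tom/y|^5\,y^2\,dy\,dz\le C\Lambda^3\eps^6\qquad\text{over any period.}
\]
By \eqref{green} with $N=4$, $|\tu/y|\le C\Lambda^{3/5}\eps^{6/5}$, that is, $|\tu/x|\le C\Lambda^{3/5}\eps^{1/5}$. On the other hand, $D(\omega/x)=-(u/x)(\omega/x)$, so $\Lambda\le C$ as long as $|\tu/x|\le1$. By continuity, $|\tu/x|\le C\eps^{1/5}$ on $[0,T']$. In particular $u_x\to\uh_x$ uniformly on the axis. We conclude with \eqref{corner}, which also holds for $\eps=0$.
\end{proof}

\section{The momentum balance on the wall}\label{s:wall}

\subsection{Exact identities}

The non-hydrostatic pressure on the wall is
\[
q=p|_{z=0}-\int_0^1p\,dz=-\int_0^1(1-z)\,p_z\,dz .
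\]
Since $-p_z=\eps W_t+\eps(uW)_x+(W^2)_z$,
\begin{equation}\label{q}
q=\int_0^1W^2dz+\eps\partial_t\int_0^1(1-z)W\,dz+\eps\partial_x\int_0^1(1-z)uW\,dz .
\end{equation}
The horizontal momentum equation at $z=0$ is
\begin{equation}\label{wall}
U_t+\partial_x\Big(\frac12U^2-\int_0^1u^2\,dz+q\Big)=0 .
\end{equation}
For odd solutions, $\eps(uW)_x=-WW_z$ on the axis, so that
\begin{equation}\label{q0}
q(t,0)=\frac12\int_0^1W^2(t,0,z)\,dz+\eps\partial_t\int_0^1(1-z)W(t,0,z)\,dz .
\end{equation}
For such solutions we measure the inflow and the jet by
\[
Y_r(t)=-\frac1r\int_0^r(r-x)\,U(t,x)\,dx,\qquad J(t)=\frac12\int_0^t\!\!\int_0^1W^2(s,0,z)\,dz\,ds .
\]
Integrate \eqref{wall} over $[0,t]\times[0,x]$ and average over $x\in[0,r]$. By \eqref{q}, \eqref{q0} and \eqref{bdd},
\begin{equation}\label{virial}
Y_r(t)+J(t)=Y_r(0)+\frac1r\int_0^t\!\!\int_0^r\Big(\frac12U^2+\int_0^1(W^2-u^2)\,dz\Big)dx\,ds+O\Big(\eps+\frac{\eps t}r\Big).
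\end{equation}
The Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\frac1{2r}\int_0^rU^2\,dx\ge\frac3{2r^2}\,Y_r^2 .
\end{equation}
These relations will be combined with the following comparison.

\begin{lemma}\label{l:ric}
Let $Y_*,\kappa>0$ and $0\le E<\kappa Y_*^2$. If $Y$ is continuous on $[0,S]$ and $Y(t)\ge Y_*+\int_0^t(\kappa Y^2-E)\,ds$ there, then $S<\int_{Y_*}^\infty(\kappa s^2-E)^{-1}ds$.
\end{lemma}

\begin{proof}
The right-hand side $Z$ satisfies $Z'\ge\kappa Z^2-E$ as long as it is positive. It therefore increases from $Y_*$, and it is finite at time $S$.
\end{proof}

\subsection{A jet produces a shock and small scales}

\begin{lemma}\label{l:jet}
Consider a family of odd solutions of \eqref{euler}, with a fixed period at least $2$, satisfying \eqref{bdd} and \eqref{pos}. Let $M\ge1$ and $S,J_*>0$. Assume that for all small $\eps$ we have $J(S)\ge J_*$, and $|v|+|\omega|\le M$ for $0\le t\le S$, $0\le x\le1$. Then, with $c>0$ depending only on $S$ and $J_*$,
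\[
\liminf_{r\to0}\,\liminf_{\eps\to0}\frac1r\int_0^S\!\!\int_0^r|U|\,dx\,dt\ge\frac cM,\qquad\liminf_{\eps\to0}\int_0^SW_z(t,0,0)\,dt\ge\frac c{M^5}.
\]
\end{lemma}

\begin{proof}
An integration by parts gives
\begin{equation}\label{trace}
\int_0^1(1-z)\,\omega\,dz=-U-\eps\partial_x\int_0^1(1-z)W\,dz .
\end{equation}
For $r\le1$ we have $|\psi|\le M(1-z)$ and $\omega\ge0$ on $[0,r]$, so
\[
\int_0^r\!\!\int_0^1|v|^2\,dz\,dx=-\int_0^r\!\!\int_0^1\psi\omega\,dz\,dx+O(\eps)\le M\int_0^r|U|\,dx+O(\eps).
\]
Since $|Y_r|\le Mr/2$, identity \eqref{virial} yields
\[
J_*\le Mr+\frac{3M}{2r}\int_0^S\!\!\int_0^r|U|\,dx\,dt+O(\eps/r).
\]
This proves the first bound.

For the second, note that $\psi$ is bounded and vanishes on the boundary of the half strip $\{y>0,\ 0<z<1\}$. Green's formula gives
\[
W(t,0,z)=\int_0^\infty\!\!\int_0^1\Pi\,\omega\,dz'\,dy,\qquad\Pi=2\sum_{j\ge1}e^{-j\pi y}\sin(j\pi z')\sin(j\pi z).
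\]
Here $\Pi\ge0$ is the Poisson kernel of the vertical side, and $\int_0^1\Pi\,dz\le Ce^{-\pi y}$. Since $\omega=O(y)$, we may differentiate at $z=0$:
\[
W_z(t,0,0)=\int_0^\infty\!\!\int_0^1\mathcal K\,\omega\,dz'\,dy,\qquad\mathcal K=\frac{\pi\sinh(\pi y)\sin(\pi z')}{(\cosh\pi y-\cos\pi z')^2}\ge0 .
\]
For $0<\delta<\frac12$ we have $\mathcal K\ge c\delta^2e^{-\pi y}$ when $y\ge\delta$ and $\delta\le z'\le1-\delta$. The region $y>1/\eps$ contributes $O(e^{-\pi/\eps})$ to both integrals, and $0\le\omega\le M$ elsewhere. Therefore
\[
\int_0^1|W(t,0,z)|\,dz\le CM\delta+C\delta^{-2}W_z(t,0,0)+o(1).
\]
Multiplying by $M$ and integrating in time, we get
\[
2J_*\le CSM^2\delta+CM\delta^{-2}\int_0^SW_z(t,0,0)\,dt+o(1).
\]
It remains to take $\delta=c'M^{-2}$ with $c'$ small.
\end{proof}

\subsection{Breakdown without symmetry}

\begin{proof}[Proof of Theorem \ref{open}]
Let $\kappa=3/(2\pi^2)$. By \eqref{crit}, we can choose $0<Y_*<\max\varphi_0$ and $E>\langle\int_0^1u_0^2\,dz\rangle$ with $E<\kappa Y_*^2$. Set $T_1=\int_{Y_*}^\infty(\kappa s^2-E)^{-1}ds$. By conservation of energy, $\langle\int_0^1u^2dz\rangle\le E$ at all times if $\eps$ is small.

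Let $\varphi$ be the mean-free primitive of $U-\langle U\rangle$, and $Y=\max_x\varphi$. The formula $\varphi(x)=\frac1{2\pi}\int_0^{2\pi}(s-\pi)\varphi_x(x+s)\,ds$ gives $\frac12\langle\varphi_x^2\rangle\ge\kappa Y^2$. By \eqref{wall}, $\varphi_t=\langle H\rangle-H$, where $H$ is the flux in that equation. At a maximum point of $\varphi$ we have $U=\langle U\rangle$, and thus $H\le\frac12\langle U\rangle^2+q$. The Lipschitz function $Y$ therefore satisfies, almost everywhere,
\[
Y'\ge\frac12\langle\varphi_x^2\rangle-\Big\langle\int_0^1u^2dz\Big\rangle-2\|q\|_{L^\infty}\ge\kappa Y^2-E-2\|q\|_{L^\infty}.
\]
Lemma \ref{l:ric} forces $2\int_0^{T_1}\|q\|_{L^\infty}dt>\max\varphi_0-Y_*$.

We next show that $\|q\|_{L^\infty}\le C\|W\|_{L^\infty}$. In the variables $(y,z)$, the divergence of the momentum equation in \eqref{iso} is
\[
\Delta p=2\partial_z(Wu_y)-2\partial_y(Wu_z),\qquad p_z=W=0\ \text{ on the walls.}
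\]
On functions of zero vertical mean, the Neumann Green function is
\[
-\sum_{j\ge1}(j\pi)^{-1}e^{-j\pi|y-y'|}\cos(j\pi z)\cos(j\pi z'),
\]
and its gradient is bounded by the kernel in \eqref{green}. Since $\psi$ and $\Delta\psi$ are bounded, the Calder\'on--Zygmund estimate bounds $(u_y,u_z)$ in $L^4$ on unit squares. H\"older's inequality gives $|p-\int_0^1p\,dz|\le C\|W\|_{L^\infty}$, as claimed. This proves the first two bounds of the theorem.

Under \eqref{sign}, $u_0(\cdot,0)\le0$ on $[0,\pi]$, so $\max\varphi_0=\varphi_0(0)=Y_\pi(0)$. Use \eqref{virial} and \eqref{cs} with $r=\pi$. Lemma \ref{l:ric} then gives $J(T_1)\ge\max\varphi_0-Y_*-O(\eps)$. The bound on $\omega_x$ follows from Lemma \ref{l:jet}, \eqref{pos} and \eqref{corner}.
\end{proof}

\section{The Euler flow past the blow-up time}\label{s:after}

\subsection{Setting}

We return to the datum \eqref{data}, fix a large $n$, and pass to $n$-units. That is, we replace $u$ by $\frac{\tau_n}{\lambda_n}u(t_n+\tau_nt,\lambda_nx,z)$. This solves \eqref{euler} with period $2\pi/\lambda_n$ and aspect ratio $\eps/\lambda_n$, which we rename $\eps$. Both $v$ and $\omega$ are multiplied by $\tau_n/\lambda_n$. We write $\nu=\nu_n$. In this section, constants $c,C$ are independent of $n$, while $O(\eps)$ and $o(1)$ refer to $\eps\to0$ with $n$ fixed.

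By Theorem \ref{main}(i), at the new time $t=0$ we have $(u,W,\omega)\to(u_n,0,\partial_zu_n)$ uniformly. Recall that $U\le0$ on $[0,1]$ and that $U_n\to\Psi$ near the origin. So there is $Y_*\in(0,\frac12]$, independent of $n$, such that
\begin{equation}\label{Y0}
Y_1(0)\ge3Y_*\qquad\text{for small }\eps .
\end{equation}
We set $S=1/Y_*\ge2$. The main result of the section is the following.

\begin{proposition}\label{p:after}
For large $n$ there is $M\approx\nu^{-3/2}$ such that, for small $\eps$ and $0\le t\le S$,
\[
|v|+|\omega|\le M\ \text{ for }|x|\le1,\qquad\int_0^1\!\!\int_0^1u^2\,dz\,dx\le C\nu^{1/2}|\log\nu|^2 .
\]
\end{proposition}

\subsection{A local bound on the speed}

\begin{lemma}\label{l:speed}
There is $C_1$ such that, for each $R\ge C_1\nu^{-3/2}$ and all small $\eps$,
\[
|v|+|\omega|\le C_1\nu^{-1}R^{1/3}\qquad\text{for }0\le t\le S,\ |x|\le R .
\]
\end{lemma}

\begin{proof}
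By \eqref{size} and periodicity, $|\partial_zu_n|\le g(R):=C\nu^{-1}R^{1/3}$ for $|x|\le R$ and $R\ge1$. Let
\[
\Omega(R)=\limsup_{\eps\to0}\ \sup_{0\le t\le S,\ |x|\le R}|\omega| .
\]
By \eqref{green}, $|v|\le C_2\Omega(3R)+o(1)$ for $|x|\le2R$. Suppose that $C_2S\,\Omega(3R)<R$. Then, for small $\eps$, a particle lying in $|x|\le R$ at a time $t\le S$ has remained in $|x|<2R$ since time $0$. Hence $\Omega(R)\le g(2R)$.

The inequality $\Omega(R)\le g(2R)$ is trivial when $R$ exceeds the period. By the above, it passes from $3R$ to $R$ whenever $C_2S\,g(6R)<R$, and this is the case for $R\ge C_1\nu^{-3/2}$. It therefore holds for all such $R$, and the bound on $v$ follows.
\end{proof}

From now on we fix
\[
R=A\nu^{-3/2},\qquad M=C_1\nu^{-1}R^{1/3}=C_1A^{1/3}\nu^{-3/2},
\]
where $A\ge C_1$ is independent of $n$ and so large that $1+6MS\le R/2$. For large $n$ we have $R\le\nu^{-2}<\pi/\lambda_n$.

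\subsection{Comparison with a frozen profile}

We use Lemma \ref{l:rel} with the time-independent reference
\[
\bar u=U_n(x)\big(e^{-z/\nu}-m\big),\qquad B=-mU_n,\qquad G=\nu^2,\qquad\bar p=0,
\]
where $m=m(\nu)\le\nu$. By \eqref{size}, for large $n$ and small $\eps$ we have $|\bar v|\le M$ and $|\bar u-B|\le M$ on $|x|\le R$. To localize \eqref{rel}, we first bound the work of the pressure.

\begin{lemma}\label{l:press}
Let $\chi(x)$ be smooth and supported in $[0,R]$. For $0\le t\le S$,
\[
\Big|\iint\chi^2p\,\tu\Big|\le4M\iint\chi^2\en+O(\eps),
\]
uniformly for $\chi$ in a bounded set of $C^2$.
\end{lemma}

\begin{proof}
All integrals are over one period. If $\zeta_z=0$ on the walls, testing the momentum equation in \eqref{iso} with $\nabla_\eps\zeta$ gives
\begin{equation}\label{dual}
\iint p\,\Delta_\eps\zeta=-\iint v\otimes v:\nabla_\eps^2\zeta .
\end{equation}
Given $h$ of zero vertical mean, let $\zeta$ be the solution of zero vertical mean of $\Delta_\eps\zeta=h$ with this boundary condition. By Fourier series,
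\[
\|\zeta\|_{L^2}+\|\nabla_\eps\zeta\|_{L^2}\le\|\nabla_\eps^2\zeta\|_{L^2}=\|h\|_{L^2}.
\]
The choice $h=p-\int_0^1p\,dz$ shows that $p$ is bounded in $L^2$, uniformly in $\eps$.

Now take $h=\chi\tu$, and apply \eqref{dual} to $\chi\zeta$. Each derivative falling on $\chi$ brings a factor $\eps$, so
\[
\iint\chi^2p\,\tu=-\iint\chi\,\big(\bar v\otimes\bar v+v\otimes\tv+\tv\otimes\bar v\big):\nabla_\eps^2\zeta+O(\eps).
\]
The contribution of $\bar v\otimes\bar v$ is $-\eps^2\iint(\chi\bar u^2)_{xx}\zeta+O(\eps)=O(\eps)$. The other two terms are bounded by $2M\|\chi\tv\|_{L^2}\|\chi\tu\|_{L^2}\le4M\iint\chi^2\en$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:after}]
The first bound is contained in Lemma \ref{l:speed}. For the second, let $\Theta$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, with $-\Theta'$ the square of a smooth function. Set
\[
\theta(t,x)=\Theta\Big(\frac{x+6Mt}R\Big),\qquad\mathcal E(t)=\int_0^R\!\!\int_0^1\theta\,\en\,dz\,dx .
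\]
For $t\le S$ we have $\theta=1$ on $[0,1]$, $\theta_x=-\chi^2$ with $\chi$ as in Lemma \ref{l:press}, and $\theta_t=-6M\chi^2$. The flux in \eqref{rel} vanishes at $x=0$ by oddness, and $|u\en|+|(\bar u-B)k|\le2M\en$ on $[0,R]$. Together with Lemma \ref{l:press}, this gives
\[
\mathcal E'\le\iint\theta\,(I_1+I_2)+O(\eps).
\]

\smallskip
\noindent\emph{The source terms.}
We have $DG=0$. By \eqref{size}, $|\bar u_x|+|B_x|+|\bar w_z|+\nu|\bar u_{xz}|\le C$ on $[0,R]$. Since $\eps w$ is bounded, $I_2=-\eps^2\tw^2\bar w_z+O(\eps)$. Hence
\[
I_1+I_2\le C\en+f^2+\nu^2f_z^2+O(\eps).
\]
A direct computation gives
\[
f=U_nU_n'\Big[\Big(1-2m-\frac{mz}\nu\Big)e^{-z/\nu}+m^2\Big],
\]
so $\int_0^1(f^2+\nu^2f_z^2)\,dz\le C\nu(1+|x|)^{-2/3}$ by \eqref{size}. Therefore
\begin{equation}\label{gron}
\mathcal E'\le C\mathcal E+C\nu R^{1/3}+O(\eps)\le C\mathcal E+C\nu^{1/2}+O(\eps).
\end{equation}

\smallskip
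\noindent\emph{The initial value.}
Let $h=u_n-\bar u$. By \eqref{shape}, both $\nu|h_z|$ and $\big|h-h|_{z=1}\big|$ are at most $C\nu|\log\nu|(1+|x|)^{1/3}e^{-z/(2\nu)}$ on $[0,R]$. As $h$ has zero vertical mean, its $L^2_z$ norm is at most that of $h-h|_{z=1}$. Thus
\[
\mathcal E(0)\le C\nu^3|\log\nu|^2R^{5/3}+o(1)\le C\nu^{1/2}|\log\nu|^2+o(1).
\]
By \eqref{gron} and Gronwall's lemma, $\mathcal E\le C\nu^{1/2}|\log\nu|^2$ on $[0,S]$ for small $\eps$. Finally $u^2\le2\bar u^2+4\en$, and $\int_0^1\!\int_0^1\bar u^2\le C\nu$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}\textup{(ii)--(iv)}]
Take $n$ so large that Proposition \ref{p:after} gives $\int_0^S\!\int_0^1\!\int_0^1u^2\le Y_*/2$. By \eqref{virial} and \eqref{cs} with $r=1$, and by \eqref{Y0}, we have for small $\eps$
\[
Y_1(t)\ge2Y_*-J(S)+\frac32\int_0^tY_1^2\,ds,\qquad0\le t\le S .
\]
If $J(S)\le Y_*$, Lemma \ref{l:ric} would give $S<2/(3Y_*)$, which is false. Hence $J(S)>Y_*$, and Lemma \ref{l:jet} applies with $M\approx\nu_n^{-3/2}$.

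We now return to the original variables and the original $\eps$. Let $\mathcal I_n=[t_n,t_n+S\tau_n]$. In view of \eqref{scales}, we have proved that for all large $n$,
\begin{align}
\liminf_{\eps\to0}\int_{\mathcal I_n}\int_0^1W^2(s,0,z)\,dz\,ds&\ge c\,\lambda_n^2/\tau_n\approx\tau_n^2,\label{f1}\\
\liminf_{r\to0}\,\liminf_{\eps\to0}\frac1r\int_{\mathcal I_n}\int_0^r(-U)\,dx\,ds&\ge c\,\lambda_n/M\approx\tau_n^{3/2}\nu_n^{3/2},\label{f2}\\
\liminf_{\eps\to0}\ \eps\int_{\mathcal I_n}w_z(s,0,0)\,ds&\ge c\,\lambda_n/M^5\approx\tau_n^{3/2}\nu_n^{15/2},\label{f3}\\
\limsup_{\eps\to0}\ \sup_{s\in\mathcal I_n,\ z}W^2(s,0,z)&\le M^2\lambda_n^2/\tau_n^2\approx\tau_n\nu_n^{-3}.\label{f4}
\end{align}

Let $t>T$ be close to $T$, and let $n$ be the smallest index with $S\tau_n\le t-T$. Then $\mathcal I_n\subset[0,t]$, $\tau_n\approx t-T$ and $\nu_n\approx1/\ell$. By \eqref{pos}, the integrands in \eqref{f1}--\eqref{f3} are nonnegative, so $\mathcal I_n$ may be replaced by $[0,t]$ in these bounds.

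Statement (iv) now follows from \eqref{f3} and \eqref{corner}. By (i) and \eqref{bdd}, the interval $[0,T]$ contributes nothing to \eqref{f1} in the limit. This gives the lower bound in (ii).

Suppose that $u^\eps\rightharpoonup u^*$ along a subsequence. Then $\omega^\eps=u^\eps_z-\eps W_x$ is bounded and converges weakly to $u_z^*$, so $u^*$ is Lipschitz in $z$. By \eqref{trace}, $U$ converges weakly to $u^*|_{z=0}$, which is odd. Thus \eqref{f2} holds for this trace. For $s<T$ we have $u^*=\uh$, so the contribution of $[0,T]$ vanishes as $r\to0$, by dominated convergence. This proves (iii).

Finally, let $n$ be the largest index with $t\le t_n+S\tau_n$. Then $[T,t]\subset\mathcal I_n$. Since $t_n+S\tau_n-T\sim(S-1)\tau_n$, we again have $\tau_n\approx t-T$. The upper bound in (ii) follows from \eqref{f4}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Arn} V. I. Arnold, Conditions for nonlinear stability of stationary plane curvilinear flows of an ideal fluid, \emph{Dokl. Akad. Nauk SSSR} 162 (1965).
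\bibitem{Asa} K. Asano, A note on the abstract Cauchy--Kowalewski theorem, \emph{Proc. Japan Acad. Ser. A} 64 (1988).
\bibitem{BCE} R. Bianchini, M. Coti Zelati, L. Ertzbischoff, Ill-posedness of the hydrostatic Euler--Boussinesq equations and failure of hydrostatic limit, arXiv:2403.17857.
\bibitem{Bre99} Y. Brenier, Homogeneous hydrostatic flows with convex velocity profiles, \emph{Nonlinearity} 12 (1999).
\bibitem{Bre03} Y. Brenier, Remarks on the derivation of the hydrostatic Euler equations, \emph{Bull. Sci. Math.} 127 (2003).
\bibitem{BKL} J. Bricmont, A. Kupiainen, G. Lin, Renormalization group and asymptotics of solutions of nonlinear parabolic equations, \emph{Comm. Pure Appl. Math.} 47 (1994).
\bibitem{CINT} C. Cao, S. Ibrahim, K. Nakanishi, E. S. Titi, Finite-time blowup for the inviscid primitive equations of oceanic and atmospheric dynamics, \emph{Comm. Math. Phys.} 337 (2015).
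\bibitem{CT} C. Cao, E. S. Titi, Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics, \emph{Ann. of Math.} 166 (2007).
\bibitem{CISY} S. Childress, G. R. Ierley, E. A. Spiegel, W. R. Young, Blow-up of unsteady two-dimensional Euler and Navier--Stokes solutions having stagnation-point form, \emph{J. Fluid Mech.} 203 (1989).
\bibitem{CGM} C. Collot, T.-E. Ghoul, N. Masmoudi, Singularity formation for Burgers equation with transverse viscosity, arXiv:1803.07826.
\bibitem{CIL} C. Collot, S. Ibrahim, Q. Lin, Stable singularity formation for the inviscid primitive equations, arXiv:2112.09759.
\bibitem{CIQ} C. Collot, S. Ibrahim, L. Qian, Near-blowup asymptotic analysis and analytical extension for the inviscid primitive equations, arXiv:2610.28403.
\bibitem{Gre} E. Grenier, On the derivation of homogeneous hydrostatic equations, \emph{M2AN Math. Model. Numer. Anal.} 33 (1999).
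\bibitem{HKN} D. Han-Kwan, T. T. Nguyen, Ill-posedness of the hydrostatic Euler and singular Vlasov equations, \emph{Arch. Ration. Mech. Anal.} 221 (2016).
\bibitem{ISG} D. Iftimie, T. C. Sideris, P. Gamblin, On the evolution of compactly supported planar vorticity, \emph{Comm. Partial Differential Equations} 24 (1999).
\bibitem{KS} A. Kiselev, V. \v Sver\'ak, Small scale creation for solutions of the incompressible two-dimensional Euler equation, \emph{Ann. of Math.} 180 (2014).
\bibitem{KTVZ} I. Kukavica, R. Temam, V. Vicol, M. Ziane, Local existence and uniqueness for the hydrostatic Euler equations on a bounded domain, \emph{J. Differential Equations} 250 (2011).
\bibitem{LT} J. Li, E. S. Titi, The primitive equations as the small aspect ratio limit of the Navier--Stokes equations: rigorous justification of the hydrostatic approximation, \emph{J. Math. Pures Appl.} 124 (2019).
\bibitem{MW} N. Masmoudi, T. K. Wong, On the $H^s$ theory of hydrostatic Euler equations, \emph{Arch. Ration. Mech. Anal.} 204 (2012).
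\bibitem{Nis} T. Nishida, A note on a theorem of Nirenberg, \emph{J. Differential Geom.} 12 (1977).
\bibitem{Ren} M. Renardy, Ill-posedness of the hydrostatic Euler and Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 194 (2009).
\bibitem{Wong} T. K. Wong, Blowup of solutions of the hydrostatic Euler equations, \emph{Proc. Amer. Math. Soc.} 143 (2015).
\bibitem{Zak} V. E. Zakharov, Benney equations and quasiclassical approximation in the method of the inverse problem, \emph{Funct. Anal. Appl.} 14 (1980).
\end{thebibliography}

\end{document}
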